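\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand\cM{{\mathcal M}}
\newcommand\cP{{\mathcal P}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\PP{{\mathbf P}}
\newcommand\EE{{\mathbf E}}
\newcommand\Id{{\mathbf 1}}
\newcommand\ve{\varepsilon}
\newcommand\fe{{\mathfrak e}}
\newcommand\vv{{\mathsf v}}
\newcommand\Var{\operatorname{Var}}

\begin{document}

\title[Limit Theorems for Random Lorentz Tubes]{Sinai Localization, Anomalous Transport and the Central Limit Theorem for Random Lorentz Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
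We consider a particle in an infinite tube of dispersing scatterers, acted upon by a weak force. Both the scatterers and the force are random, and we assume neither an invariant measure nor a minimal drift. We construct an effective potential and use it to show that this deterministic system goes through the phases of the one-dimensional random walk in random environment. In the transient case there is an exponent $\kappa$ such that the displacement is $n^{\kappa+o(1)}$ for $\kappa\le1$, the speed is positive for $\kappa>1$, and the Central Limit Theorem holds for $\kappa>2$ but fails for $1<\kappa<2$. In the recurrent case, unless every periodic arrangement of the cells is recurrent, the particle is localized at distance of order $\log^2n$, as in Sinai's walk. For a random electric field with a Gaussian thermostat, the exponent and the limit law in the recurrent case are explicit.
\end{abstract}
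\maketitle
\tableofcontents

\section{Introduction}

A random Lorentz gas is a billiard whose scatterers are drawn once and for all, independently in the cells of a lattice \cite{Le03,Le06}. The basic question is how far the particle travels. Along suitable prescribed sequences of tables the dynamics is well understood: Demers and Liverani proved loss of memory \cite{DL22} and a Central Limit Theorem \cite{DL25}. In a Lorentz gas, however, the sequence is chosen by the particle, which keeps returning to cells it has already seen. In \cite{DL25} the control of this sequence is identified as the missing step, and the case with a drift is proposed as the first target; see also the survey \cite{DL26}. For gases extended in one direction, called tubes, recurrence in the absence of forces was proved in \cite{CLS10}, and qualitative ergodic properties of aperiodic gases are studied in \cite{Le03,CL26}. Deterministic walks in random environment driven by expanding maps are treated in \cite{AL20,DK23}; the second paper obtains a Central Limit Theorem under a strong drift. For periodic billiards with forces we refer to \cite{CELS,Ch01,Ch08}.

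For a one-dimensional \emph{random} walk in random environment the answer is classical, and the Central Limit Theorem is only a part of it. A transient walk may have zero speed \cite{So75}, its scaling is dictated by an exponent $\kappa$ \cite{KKS}, and a recurrent walk is typically localized at distance $\log^2n$ \cite{Si82,Ke86}. This picture extends to walks on a strip \cite{BG00,BG08,DG13}. We prove that it also describes random Lorentz tubes with arbitrary weak forces. We are not aware of a previous proof of Sinai localization, or of this hierarchy of regimes, for a billiard.

The results are stated in Section~\ref{sec:setting}. They rest on a harmonic coordinate, in the spirit of \cite{Ko85}, for the Markov chain of standard pairs of \cite{CD09}. Its properties are listed in Section~\ref{sec:pairs} and exploited in Sections~\ref{sec:quenched} and \ref{sec:random}. The logarithm of its slope is the effective potential, which plays the role of the one defined by products of matrices in \cite{BG00,BG08}.

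The construction is in Section~\ref{sec:functionals}. Distinct standard pairs never merge, so there is no finite-dimensional reduction to start from. We use instead an energy argument. Without forces, the increments of a harmonic function along the unstable partition define a Dirichlet form, and the local ergodic theorem shows that this form controls the oscillation of the function. It follows that a harmonic function with bounded local oscillation is determined, up to a constant, by one number, its flux. This statement survives the addition of a weak force, and turns the harmonic equation into a scalar recursion. The comparison of nearby curves that we use is modelled on the matching arguments of \cite{Ch08,DZ13}. Section~\ref{sec:thermostat} computes the potential for thermostatted electric fields.

Let us be precise about the limits of the paper. We treat tubes, not the planar gas. The force is small and there are finitely many kinds of cells. We do not obtain the stable laws expected for $\kappa<2$, the fine behaviour at $\kappa=1,2$, or a limit law in the exceptional recurrent case, where we only prove diffusive bounds.

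\subsection*{Notation}
The symbols $\bP,\bE$ refer to the environment, $P,E$ to the dynamics in a fixed environment, and $\PP,\EE$ to both together. Time is the number of collisions. The positive constants $C,c$ may change from line to line and do not depend on the realization of the environment. We write $a\asymp b$ for $cb\le a\le Cb$.

\section{Setting and Main Results}\label{sec:setting}

We begin with an example in which everything can be computed.

\subsection{Random Electrostatic Fields: A Preview}
Cut a cylinder into unit cells, and give each cell, independently, one of finitely many patterns of scatterers and of electrostatic field $-\nabla U$. The precise assumptions are in Section~\ref{sec:model}. Suppose that the increment $u_z=U(z+1,0)-U(z,0)$ depends only on the pattern of cell $z$. Between collisions the unit velocity $\mathbf v$ obeys the thermostatted equation of \cite{CELS},
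\begin{equation}\label{eq:thermostat}
\dot{\mathbf v}=-\nabla U+(\nabla U\cdot\mathbf v)\mathbf v .
\end{equation}
Let $z_n$ be the cell of the $n$th collision.

\begin{thm}\label{thm:preview}
Assume that $\|\nabla U\|_{C^2}$ is small enough and that $u_0$ is not identically zero.
\begin{enumerate}[a)]
\item If $\bE u_0=0$, then $\bE(u_0^2)\,z_n/\log^2n$ converges in law to the distribution with density
\begin{equation}\label{eq:kesten}
\frac2\pi\sum_{k\ge0}\frac{(-1)^k}{2k+1}\exp\Big(-\frac{(2k+1)^2\pi^2}{8}|x|\Big).
\end{equation}
\item If $\bE u_0<0$, let $\kappa$ be the positive root of $\bE e^{\kappa u_0}=1$, or $\infty$ if there is none. Then $z_n=n^{\kappa+o(1)}$ if $\kappa\le1$, and the speed is positive if $\kappa>1$. The Central Limit Theorem holds if $\kappa>2$ and fails if $1<\kappa<2$.
\end{enumerate}
\end{thm}

If $u_0=-\eta$ with probability $p>\frac12$ and $u_0=\eta$ otherwise, then $\kappa=\eta^{-1}\log\frac p{1-p}$. So every regime occurs for arbitrarily weak fields, whatever the scatterers.

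\subsection{General Framework and Limit Theorems}\label{sec:model}
Let $\mathcal A$ be a finite set and $\Omega=\mathcal A^{\bZ}$, with shift $\mathsf s$. Let $\bP$ be a Bernoulli measure giving positive weight to each letter. Each $\omega\in\Omega$ determines scatterers in the cylinder $\bR\times\mathbb S$, where $\mathbb S$ is a circle. Those of cell $z$, that is, those with barycentre in $[z,z+1)\times\mathbb S$, are determined by $(\omega_{z-1},\omega_z,\omega_{z+1})$ in a translation covariant way. We assume the following for all $\omega$.
\begin{enumerate}[\bf (G-1)]
\item The scatterers are closed, disjoint and convex, with $C^4$ boundary of positive curvature.
\item Every straight segment of a certain fixed length meets the interior of a scatterer.
\end{enumerate}
After grouping cells and rescaling, we may suppose that each cell contains a scatterer and that consecutive collisions occur in equal or adjacent cells. The particle is reflected elastically, and between collisions it moves according to
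\[
\dot{\mathbf x}=(\cos\vartheta,\sin\vartheta),\qquad \dot\vartheta=f(\mathbf x,\vartheta),\qquad \|f\|_{C^2}\le\ve .
\]
This includes \eqref{eq:thermostat}, non-gradient fields and magnetic fields. A \emph{tube} is a sequence $\omega$ together with any such force $f$. In a \emph{random tube} the force on $[z,z+1)\times\mathbb S$ is also a covariant function of $(\omega_{z-1},\omega_z,\omega_{z+1})$. Its \emph{periodic tubes} are those given by periodic $\omega$.

Let $T$ be the collision map on $\cM=\bigsqcup_z\cM_z$, where $\cM_z$ consists of the collisions in cell $z$. In the usual coordinates let $d\mu=\cos\varphi\,dr\,d\varphi$, and let $\mu_z$ be the normalized restriction of $\mu$ to $\cM_z$. Under $\PP$, the environment has law $\bP$ and the initial point has law $\mu_0$. An orbit is \emph{recurrent} if $\limsup z_n=+\infty$ and $\liminf z_n=-\infty$.

\begin{thm}\label{thm:potential}
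If $\ve$ is small enough, depending only on the scatterers, one can attach to every tube a sequence $(V_z)_{z\in\bZ}$, with $V_0=0$, having the following properties.
\begin{enumerate}[a)]
\item The increment $V_{z+1}-V_z$ is bounded and translation covariant. It changes by at most $Ce^{-cn}$ if the tube is modified at distance greater than $n$ from cell $z$.
\item Let $\Sigma_\pm=\sum_{\pm z>0}e^{V_z}$. If $\Sigma_+=\Sigma_-=\infty$, then $\mu$-almost every orbit is recurrent. If $\Sigma_+<\infty=\Sigma_-$, then $z_n\to+\infty$ almost everywhere, and symmetrically.
\end{enumerate}
\end{thm}

For a random tube, then, $V_{z+1}-V_z=v(\mathsf s^z\omega)$ with $v$ H\"older continuous on $\Omega$. Set
\[
\sigma^2=\lim_{n\to\infty}\frac{\Var V_n}n,\qquad \Lambda(p)=\lim_{n\to\infty}\frac1n\log\bE e^{pV_n},\qquad \kappa=\sup\{p>0:\Lambda(p)<0\}.
\]
By symmetry we may assume $\bE v\le0$. Our main result is the following.

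\begin{thm}\label{thm:main}
Consider a random tube with $\ve$ as in Theorem~\ref{thm:potential}.
\begin{enumerate}[A)]
\item If $\bE v=0$, the orbit is $\PP$-a.s.\ recurrent, and exactly one of the following holds.
\begin{enumerate}[i)]
\item All periodic tubes are recurrent. Then $E_{\mu_0}z_n^2\asymp n$ for all $\omega$ and all large $n$.
\item Some periodic tube is not recurrent. Then $\sigma>0$, and there are $b_n(\omega)$ such that $(z_n-b_n)/\log^2n\to0$ in $\PP$-probability. Moreover $\sigma^2z_n/\log^2n$ converges in law to the density \eqref{eq:kesten}.
\end{enumerate}
\item If $\bE v<0$, then $z_n\to+\infty$ $\PP$-a.s.\ and $\kappa\in(0,\infty]$. The exponent $\kappa$ is finite if and only if in some periodic tube the particle escapes to $-\infty$.
\begin{enumerate}[i)]
\item If $\kappa\le1$, then $\log z_n/\log n\to\kappa$ $\PP$-a.s.
\item If $\kappa>1$, then $z_n/n\to\vv$ $\PP$-a.s., for a constant $\vv>0$.
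\item If $1<\kappa<2$, then $(z_n-\vv n)/\sqrt n$ is not tight under $\PP$.
\item If $\kappa>2$, then under $\PP$ it converges in law to a centred Gaussian of positive variance.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{rem}
No growth of the variance is assumed in B)\,iv); it is part of the conclusion. The dichotomy in A) and the finiteness of $\kappa$ are decided by periodic tables. In particular, a single periodic arrangement carrying a current is enough to localize a recurrent random tube.
\end{rem}

\section{Standard Pairs and the Harmonic Coordinate}\label{sec:pairs}

An \emph{unstable curve} $W$ is the graph of a function $\varphi(r)$ which lies in one homogeneity strip, and whose slope is uniformly Lipschitz and belongs to a fixed compact subinterval of $(0,\infty)$. We write $|W|$ for the length of its $r$-interval. A \emph{standard pair} $\ell$ is such a curve with a probability density whose logarithm is uniformly $\frac13$-H\"older. A \emph{family} is a finite measure on standard pairs, and $Z$ denotes the integral of $|W|^{-1}$ against it. Foliating by segments represents $\mu_z$ as a family with $Z\le C$.

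We use the following known facts, where $\theta\in(0,1)$ and the class of pairs is chosen, as usual, to be invariant.
\begin{enumerate}[\bf (H-1)]
\item The image $T^n\ell$ is a countable convex combination of standard pairs, its components. Their preimages have length at most $C\theta^n$. The component $\ell_n$ containing $T^nx$, with curve $W_n$, is a Markov chain when $x$ has law $\ell$. We denote its law by $P_\ell$ and its transition operator by $\cP$.
\item (Growth lemma.) $E_\ell|W_n|^{-1}\le C(1+\theta^n|W|^{-1})$.
\item Homogeneous stable manifolds are uniformly transversal to unstable curves. The points whose stable manifold ends within distance $\eta$ have $\ell$-measure at most $C\eta/|W|$. Suppose that a stable manifold meets two unstable curves at distance $\eta$, and that their tangents there differ by an angle $\eta'$. Then the holonomy has Jacobian $\exp O(\eta^{1/3}+\eta')$ at that point, and after $n$ steps both the distance and the angle are $O(\theta^n)$.
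\item For $f=0$, the map, denoted $T_0$, preserves $\mu$ and is reversible. The conditional measures $\ell_x$ of $\mu_z$ on the homogeneous unstable manifolds $W^u(x)$ form a family with $Z\le C$, and the components of $T_0\ell_x$ are again of this form. An invariant function which, on a set of full measure, is constant along local stable and along local unstable manifolds is constant a.e.
\end{enumerate}
See \cite[Chapters 4, 5 and 7]{CM06} and, with forces, \cite{Ch01,Ch08,DZ13}. These references deal with tables on a torus. The proofs follow a short curve or an orbit one collision at a time, and see the table only through bounds on curvatures, free flights and derivatives. They therefore hold in all tubes with uniform constants; compare \cite{SYZ13,DL22}. The last assertion of (H-4) follows from the local ergodic theorem for aperiodic gases \cite[Section 4]{Le03}, which does not require recurrence, applied to the lift of the tube to the plane.

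Call a pair \emph{long} if $|W|\ge l_0$, and let $\varsigma$ be the first time $k\ge1$ at which $\ell_k$ is long. We fix $l_0$ so small that $P_{\mu_z}(\ell_n\text{ is long})\ge\frac34$ for all $n$, and that, by (H-2), a fixed power of $\cP$ halves $|W|^{-1}$ on pairs that are not long. Then
\begin{equation}\label{eq:return}
P_\ell(\varsigma>k)\le Ce^{-ck}|W|^{-1}.
\end{equation}
By (H-2) and the Cauchy--Schwarz inequality, a long pair in cell $z$ satisfies
\begin{equation}\label{eq:excursion}
E_\ell\sum_{k<\varsigma}\Id_{\{z_k=y\}}|W_k|^{-1/2}\le Ce^{-c|y-z|}.
\end{equation}
The same holds for $\mu_z$.

The next proposition contains all the dynamical input. Its proof is postponed to Section~\ref{sec:functionals}.

\begin{prop}\label{prop:coordinate}
There are $C_*,K$ such that for every small $\delta>0$ the following holds if $\ve$ is small enough. For each tube there are a sequence $V$ with $|V_{z+1}-V_z|\le\delta$ satisfying Theorem~\ref{thm:potential}\,a), a piecewise linear function $\phi$ with $\phi'\asymp e^{V_z}$ on $[z,z+1]$, and a real function $\zeta$ of standard pairs, with these properties.
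\begin{enumerate}[a)]
\item If $\ell$ is in cell $z$, then $|\zeta(\ell)-z|\le m(\ell):=C_*(1+\log^+|W|^{-1})$. Setting $\zeta_n=\zeta(\ell_n)$, the process $X_n=\phi(\zeta_n)$ is a martingale.
\item If $\ell$ is long and in cell $z$, then $E_\ell|X_K-\phi(z)|\ge|X_0-\phi(z)|+2e^{V_z}$.
\item Suppose $\Sigma_-=\infty$. Let $u$ be a function of the itinerary $(z_n)_{n\ge0}$, with $0\le u\le1$ and $u=u\circ T$ on the cells $z<b$. Then there is a number $u^*$ such that
\[
|\ell(u)-u^*|\le Ce^{-c(b-z)}|W|^{-1/2}\qquad\text{for all $\ell$ in a cell }z<b.
\]
\end{enumerate}
The constants in $\phi'\asymp e^{V_z}$ do not depend on $\delta$.
\end{prop}

From now on $\delta$ is small in terms of $C_*$, $K$ and the constants in \eqref{eq:return} and \eqref{eq:excursion}.

\section{Proof of Theorem \ref{thm:potential}}\label{sec:quenched}

We derive two estimates which hold in every tube, as do their mirror images. Let $\tau_b$ be the hitting time of cell $b$.

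\begin{lem}\label{lem:climb}
Start from a long pair in cell $z$, or from $\mu_z$. For $z\le b\le y$ and $n\ge1$,
\[
P\Big(\max_{k\le n}\zeta_k\ge y+1\Big)\le Cn\,e^{V_b-V_y}.
\]
\end{lem}
\begin{proof}
Let $Y_k=(X_k-\phi(b))^+$. The difference $Y_{k+1}-Y_k-\Id_{\{\zeta_k>b\}}(X_{k+1}-X_k)$ vanishes unless $b$ lies between $\zeta_k$ and $\zeta_{k+1}$. In that case it is at most $|X_{k+1}-\phi(b)|$, and $|\zeta_{k+1}-b|\le m(\ell_k)+m(\ell_{k+1})+1$. By (H-2) its expectation is at most $Ce^{V_b}$, and so is that of $Y_0$. Hence $EY_n\le Cne^{V_b}$. Since $\phi(y+1)-\phi(b)\ge ce^{V_y}$, Doob's inequality concludes the proof.
\end{proof}

\begin{lem}\label{lem:green}
Let $\ell$ be a long pair in cell $z\le b$. For $y\le b$ and $a<z$,
\begin{gather}
E_\ell\sum_{k\le\tau_b}\Id_{\{z_k=y\}}|W_k|^{-1/2}\le Cg(y),\qquad g(y):=\sum_{i=\max\{y,z\}}^be^{V_i-V_y},\label{eq:green}\\
P_\ell\Big(\inf_{k\le\tau_b}\zeta_k\le a\Big)\le C\sum_{i=z}^be^{V_i}\Big/\sum_{i=a}^be^{V_i}.\label{eq:ruin}
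\end{gather}
\end{lem}
\begin{proof}
Let $\tau=\min\{\tau_b,n\}$, and let $G(y)$ be the left side of \eqref{eq:green} with $\tau$ in place of $\tau_b$. For a large constant $A\le\delta^{-1}$, put $O=E_\ell(X_{\tau+K}-\phi(b+A))^+<\infty$.

By Proposition~\ref{prop:coordinate}\,b) and the identity $2x^+=|x|+x$, after each long visit to $y$ the submartingale $(X_k-\phi(y))^+$ gains at least $e^{V_y}$ in expectation within $K$ steps. So the expected number of long visits to $y$ up to time $\tau$ is at most
\[
Ke^{-V_y}\big[E_\ell(X_{\tau+K}-\phi(y))^+-(X_0-\phi(y))^+\big]\le Cg(y)+Ce^{-V_y}(Ae^{V_b}+O).
\]
Every time belongs to the excursion following a long time. We apply \eqref{eq:excursion} and use $g(i)\le(1+|i-y|)e^{2\delta|i-y|}g(y)$ to obtain
\begin{equation}\label{eq:G}
G(y)\le Cg(y)+Ce^{-V_y}(Ae^{V_b}+O).
\end{equation}
If a pair $\ell'$ in a cell $y\le b+K$ has $\zeta(\ell')>b+A$, then $m(\ell')\ge b+A-y$. Therefore
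\[
(\phi(\zeta(\ell'))-\phi(b+A))^+\le Ce^{V_b}e^{-c(b+A-y)}|W'|^{-1/2}.
\]
Together with (H-2) and \eqref{eq:G}, this gives
\[
O\le Ce^{V_b-cA}\sum_{y\le b}e^{-c(b-y)}G(y)\le Ce^{-cA}(Ae^{V_b}+O).
\]
For $A$ large we get $O\le Ce^{V_b}$. As $e^{V_b-V_y}\le g(y)$, \eqref{eq:green} follows on letting $n\to\infty$. Finally,
\[
E_\ell(\phi(b)-X_\tau)^+=\phi(b)-X_0+E_\ell(X_\tau-\phi(b))^+\le C\sum_{i=z}^be^{V_i},
\]
and \eqref{eq:ruin} is Doob's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
Part a) is in Proposition~\ref{prop:coordinate}. For b), long times occur infinitely often by \eqref{eq:return}, so we may start from a long pair. Suppose $\Sigma_-=\infty$ and let $b\ge z_0$. On $\{\tau_b=\infty\}$ each cell is visited finitely often, by \eqref{eq:green}. Hence $z_n\to-\infty$, and $\zeta_n\to-\infty$ along long times. This has probability zero by \eqref{eq:ruin}. Thus $\limsup z_n=+\infty$, and symmetrically $\liminf z_n=-\infty$ if $\Sigma_+=\infty$. If instead $\Sigma_+<\infty$, letting $b\to\infty$ in \eqref{eq:green} shows that each cell is visited finitely often. So $z_n\to+\infty$.
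\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:random}

We use classical facts on H\"older functions of a Bernoulli shift \cite{PP90,Bi68}. The function $\Lambda$ is convex and analytic, $\Lambda'(0)=\bE v$, and $\bE e^{pV_n}\le C_pe^{n\Lambda(p)}$. If $\bE v=0$, then $\sigma=0$ if and only if $V$ is uniformly bounded, and this happens if and only if all periodic averages of $v$ vanish. If $\sigma>0$, then $V$ satisfies Donsker's invariance principle. If $\bE v<0$, then $\kappa>0$, and $\kappa<\infty$ if and only if some periodic average of $v$ is positive. By Theorem~\ref{thm:potential}\,b), the sign of a periodic average decides the behaviour of the corresponding tube. This proves the assertions on recurrence, transience and periodic tubes.

\subsection{The Recurrent Case}
If $V$ is bounded, then $|X_n-\phi(0)|\asymp|\zeta_n|$. The increments of $X$ have bounded second moments, by Proposition~\ref{prop:coordinate}\,a) and (H-2). By Proposition~\ref{prop:coordinate}\,b), they have variance at least $c$ over the $K$ steps following any long time. This proves A)\,i).

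Let now $\sigma>0$. By Skorokhod's representation we may assume that $V_{\lfloor x\log^2n\rfloor}/\log n$ converges locally uniformly to $w(x)$, where $w/\sigma$ is a two-sided Brownian motion. We measure positions in units of $\log^2n$. With probability tending to one, up to time $2n$ we have $m(\ell_k)\le(\log n)^{3/2}$, and any $(\log n)^{3/2}$ consecutive times include a long one. So we may identify $z_k$ with $\zeta_k$, and wait for a long pair after any stopping time. Lemmas~\ref{lem:climb} and \ref{lem:green} then give the following rules and their mirror images. Each holds with probability tending to one, for $0<s\le1$, with errors $o(1)$ in position.
\begin{enumerate}[(R1)]
\item From $b$, the particle does not pass $y>b$ within $2n^s$ steps if $w(y)-w(b)>s$.
\item It leaves $[a,b]$ within $n^s$ steps if $w(y')-w(y)<s$ for all $a\le y\le y'\le b$.
\item From $x\in(a,b)$, it reaches $b$ before passing $a$ if $w(a)>\max_{[x,b]}w$, provided (R2) applies to $[a,b]$ with $s<1$.
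\end{enumerate}

Almost surely $w$ has a valley of depth one around the origin \cite{Si82,NP89}. This consists of points $a_-<\mathsf b<a_+$, with $a_-<0<a_+$, such that:
\begin{itemize}
\item $\mathsf b$ is the unique minimum of $w$ on $[a_-,a_+]$;
\item $a_\pm$ is the unique maximum of $w$ between $\mathsf b$ and $a_\pm$, and $w(a_\pm)>w(\mathsf b)+1$;
\item the largest rise met when moving from $a_\pm$ to $\mathsf b$ is less than $1$.
\end{itemize}
The law of $\sigma^2\mathsf b$ is \eqref{eq:kesten}, by \cite{Ke86}.

Let $I_h$ be the closure of the component of $\{w<w(\mathsf b)+h\}$ containing $\mathsf b$. Let $H(h)$ be the largest rise met when moving towards $\mathsf b$ inside $I_h$. Fix $h_1>1$ with $w(\mathsf b)+h_1<w(a_\pm)$, and a small $h_0>0$. There is $\eta>0$ such that $H(h_1)+\eta<1$ and
\[
H(h)\le h-3\eta\qquad\text{for }h\in[h_0,h_1].
\]
Indeed, a rise inside $I_h$ of nearly the full height $h$ would start at a near minimum of $w$. It would then start close to $\mathsf b$, and so be small.

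By (R2) and (R3) the particle reaches $\mathsf b$ in $o(n)$ steps. By (R1) it then stays in $I_{h_1}$ until time $n$. Now suppose that it is in $I_h$ during $[n-2n^s,n]$, where $s=H(h)+\eta$. By (R2) it visits $\mathsf b$ during $[n-2n^s,n-n^s]$. By (R1) it stays in $I_{h'}$ during $[n-n^s,n]$, where $h'=s+\eta\le h-\eta$. If $h'\ge h_0$, then $H(h')+\eta<s$, so the argument can be repeated with $h'$. After finitely many steps the particle is in $I_{h_0}$ at time $n$.

Since $I_{h_0}$ shrinks to $\mathsf b$ as $h_0\to0$, the law of $z_n/\log^2n$ in the given environment concentrates at $\mathsf b$. This proves A)\,ii), with $b_n(\omega)$ a median of $z_n$ under $\mu_0$.

\subsection{The Transient Case}
Let $N_y$ be the total number of visits to cell $y$, and set
\[
S_n=\sum_{y\le n}N_y,\qquad R_y=\sum_{i\ge y}e^{V_i-V_y}.
\]
Then $\bE R_0^p<\infty$ for $p<\kappa$. We use \eqref{eq:green} with $b=\infty$.

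\begin{lem}\label{lem:mixing}
The following hold.
\begin{enumerate}[a)]
\item Starting from a long pair or from some $\mu_z$, we have $EN_y^p\le C_pR_y^p$ for all $p>0$.
\item For $b\ge0$, the $\PP$-probability of visiting $b-d$ after time $\tau_b$ is at most $Ce^{-cd}$.
\item There is a stationary law $\bQ$ for $(N_y)_{y\in\bZ}$ which is strongly mixing at an exponential rate. The laws of $(N_y)_{y\ge d}$ under $\PP$ and $\bQ$ differ by at most $Ce^{-cd}$ in total variation.
\end{enumerate}
\end{lem}
\begin{proof}
a) Write $N_y=\sum_j\xi_j$, where $\xi_j$ counts the visits during the $j$th excursion between long times. By \eqref{eq:return}, an excursion starting in cell $i$ has $E\xi_j^p\le C_pe^{-c|i-y|}$. By \eqref{eq:green}, the expected sum of these bounds is at most $C_pR_y$. For integer $p$ the claim follows by induction, from
\[
N_y^p\le C_p\sum_j\Big[\xi_j^p+\xi_j\Big(\sum_{j'>j}\xi_{j'}\Big)^{p-1}\Big].
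\]
Jensen's inequality gives the other values of $p$.

b) By \eqref{eq:green}, $E|W_{\tau_b}|^{-1/2}\le CR_b$. Hence, by \eqref{eq:return}, a long time occurs within $d/2$ steps of $\tau_b$, except with probability $Ce^{-cd}R_b$. From then on the expected number of visits to $b-d$ is at most $C\sum_{i\ge b-d/2}e^{V_i-V_{b-d}}$. A probability is at most its $p$th power for $0<p<1$. Taking $p$ small and averaging over $\omega$ proves b), for any starting cell $z\le b$.

c) Proposition~\ref{prop:coordinate}\,c) applies to the indicator of any event determined by $(N_y)_{y\ge b}$. So the law of this sequence under $\mu_z$ converges in total variation as $z\to-\infty$, at an exponential rate. Averaging the limit over $\omega$ defines $\bQ$, and gives stationarity and the last claim.

To prove mixing, start from $\mu_z$ with $z\le0$. Let $A$ depend on $(N_y)_{y\le0}$ and $B$ on $(N_y)_{y\ge3d}$, with $d$ large. Let $A'$ be the event $A$ with visits counted only up to time $\tau_d$. By b), we may replace $A$ with $A'$ at a cost $Ce^{-cd}$ on average over $\omega$. The Markov property at $\tau_d$ and Proposition~\ref{prop:coordinate}\,c) give
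\[
|P(A'\cap B)-P(A')P_{\mu_{2d}}(B)|\le\min\{1,Ce^{-cd}R_d\}.
\]
Here $P(A')$ depends only on the letters $\omega_y$ with $y\le d+3$. By b) again, $P_{\mu_{2d}}(B)$ is within $Ce^{-cd}$, on average, of a function of the remaining letters. We conclude by independence, and let $z\to-\infty$.
\end{proof}

By Lemma~\ref{lem:mixing}\,b) and the Borel--Cantelli lemma, almost surely for large $n$,
\begin{equation}\label{eq:invert}
S_{n-\lceil\log^2n\rceil}\le\tau_n\le S_n,\qquad \max_{k\le n}z_k-z_n=O(\log^2n).
\end{equation}
Statements about $S_n$ therefore pass to $z_n$ by the usual inversion. By a), b) and H\"older's inequality, $\sum_{y<0}N_y\in L^p(\PP)$ for $1\le p<\kappa$.

We also need traps. If $\kappa<p<\infty$, then $\bP$-a.s.\ for all large $n$ there are $b,y$ such that
\begin{equation}\label{eq:trap}
n/2\le b<y\le\min\{n,b+C\log n\},\qquad V_y-V_b\ge p^{-1}\log n .
\end{equation}
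Indeed, with $a=\Lambda'(\kappa)>0$, the G\"artner--Ellis theorem gives $\bP(V_k\ge a'k)\ge e^{-\kappa ak-o(k)}$ for $a'<a$. Up to a bounded error, the increments of $V$ over disjoint intervals are independent. Take $a'$ close to $a$ and $k$ slightly larger than $(pa')^{-1}\log n$, and apply the Borel--Cantelli lemma.

\begin{proof}[Proof of B)\,i) and ii)]
If $\kappa>1$, the ergodic theorem for $\bQ$ gives $S_n/n\to\vv^{-1}:=\int N_0\,d\bQ\in[1,\infty)$, which is ii).

Let $\kappa\le1$. For $p<\kappa$ we have $\EE(\sum_{y=0}^nN_y)^p\le Cn$. So $S_n\le n^{1/\kappa+o(1)}$ a.s., and $z_n\ge n^{\kappa-o(1)}$. Conversely, let $\kappa<p<p'$. By \eqref{eq:trap} and Lemma~\ref{lem:climb}, the probability that $\zeta$ exceeds $n^{p'}+2$ by time $n$ is at most $Cn^{1-p'/p}$ for large $n$. This is summable along powers of $2$. Since $|\zeta_n-z_n|=O(\log n)$ a.s., i) follows.
\end{proof}

\begin{proof}[Proof of B)\,iii)]
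Suppose that the sequence is tight. Then $\tilde S_k/\sqrt k$ is tight under $\bQ$, where $\tilde S_k=\sum_{y=1}^k(N_y-\vv^{-1})$. Fix $\kappa<p<p'<p''<2$, and let $\lambda=n^{1/p''}$ and $d=\lceil\log^2n\rceil$.

Consider the first $k\le n$ with $\tilde S_k\ge3\lambda$. The next $d$ terms lower the sum by at most $d/\vv\le\lambda$. The sum of the remaining terms up to $n$ is at least $-\lambda$ with probability at least $\frac12$, and it is nearly independent of the first $k$ terms. Hence
\[
\bQ\Big(\max_{k\le n}\tilde S_k\ge3\lambda\Big)\le2\bQ(\tilde S_n\ge\lambda)+Cne^{-cd}\to0 .
\]
The same holds for $\tilde S_n-\tilde S_k$. So, with probability tending to one, every interval of $O(d)$ cells in $[1,n]$ has total occupation $O(\lambda)$.

On the other hand, take $b,y$ as in \eqref{eq:trap} with $n/2$ in place of $n$. With probability tending to one, the particle has a long time in the cells $[b-2d,b]$, because it arrives there in $O(n)$ steps and \eqref{eq:return} applies. By Lemma~\ref{lem:climb} and Lemma~\ref{lem:mixing}\,b), it then spends $n^{1/p'}$ steps within $O(d)$ cells of $b$. This is a contradiction.
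\end{proof}

\begin{proof}[Proof of B)\,iv)]
The Central Limit Theorem for strongly mixing sequences \cite[Theorem 18.5.3]{IL71} shows that $(S_n-n/\vv)/\sqrt n$ converges to a centred Gaussian. Its variance is $\lim\Var(S_n)/n$. By Lemma~\ref{lem:mixing} this holds under $\PP$ as well. It remains to show that $\Var S_n\ge cn$.

Fix $\omega$ and let $\Psi(\ell)=E_\ell S_n$. For $k\le n$, the Doob martingale of $S_n$ is $H_k=k+\Psi(\ell_k)$. Let $\ell,\ell'$ be long, with $\ell$ in cell $z\le n$ and $\zeta(\ell')\le\zeta(\ell)$, so that $\ell'$ is in a cell at most $z+C$. For $y>z+C$, Proposition~\ref{prop:coordinate}\,c) and Lemma~\ref{lem:mixing}\,a) give $|E_\ell N_y-E_{\ell'}N_y|\le Ce^{-c(y-z)}R_y$. Bounding the other terms of $\Psi(\ell)$ by \eqref{eq:green}, we get
\[
\Psi(\ell')\ge\Psi(\ell)-B_z,\qquad B_z:=C\sum_{y>z}e^{-c(y-z)}R_y+C\sum_{y\le z\le i}e^{V_i-V_y}.
\]
The sequence $B_z$ is stationary and finite. Choose $B$ so large that $\bE(R_0\Id_{\{B_0>B\}})$ is small. Then, for large $n$, the expected number of long times $k\le n$ with $B_{z_k}\le B$ is at least $n/2$.

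Start from $\ell$ at such a time. Let $D\ge\max\{K,B+1\}$ be an integer, and let $\varsigma'$ be the first long time at least $D$ steps later. The variable $e^{-V_z}(X_{\varsigma'}-X_0)$ is centred. Its second moment is bounded in terms of $D$, and its $L^1$ norm is at least $2$ by Proposition~\ref{prop:coordinate}\,b). So there are $D'$ and $p>0$, depending only on $D$, such that with probability at least $p$ we have $\varsigma'\le D'$ and $X_{\varsigma'}<X_0$. On this event $H$ has increased by at least $D-B\ge1$.

By Doob's inequality, the conditional variance of $H$ over these $D'$ steps is at least $p$. Summing over the times $k\le n-D'$ gives $D'\Var S_n\ge p(n/2-D')$.
\end{proof}

\section{Harmonic Functionals}\label{sec:functionals}

In this section we prove Proposition~\ref{prop:coordinate}. The harmonic coordinate is not a function on $\cM$, but it can be integrated against standard pairs. We first set up this calculus, then treat the case $f=0$, and finally add the force.

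\subsection{Nearby Pairs}
Two pairs on the same scatterer are \emph{$l$-twins} if $|W|=|W'|=l$ and the Hausdorff distance of their curves is at most $l^{3/2}$. Only small $l$ will matter.

\begin{lem}\label{lem:twins}
There is $C_1$ such that the following holds for all $l$-twins $\ell,\ell'$.
\begin{enumerate}[a)]
\item For each bounded function $u$ of the itinerary, $|\ell(u)-\ell'(u)|\le Cl^{1/3}\|u\|_\infty$.
\item Let $k=\lceil C_1\log(1/l)\rceil$, and cut the components of $T^k\ell$ and $T^k\ell'$ along the lines $r\in l^2\bZ$. The resulting families have $Z\le Cl^{-2}$. They can be coupled so that the two pieces are $l^2$-twins with probability at least $1-Cl^{1/3}$.
\end{enumerate}
\end{lem}
\begin{proof}
The slopes of the two curves differ by $O(l^{1/2})$, and the densities are uniform up to a factor $1+O(l^{1/3})$. By (H-3), the stable holonomy is defined outside a fraction $O(l^{1/2})$ of $W$, and its Jacobian is $1+O(l^{1/2})$. Thus points with laws $\ell$ and $\ell'$ can be coupled so as to lie on the same stable manifold with probability at least $1-Cl^{1/3}$. This gives a).

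For $C_1$ large, both families have $Z\le C$ at time $k$ before they are cut. At the images of coupled points, the distance and the angle are at most $l^4$. Except with probability $Cl^2$, both images lie in pieces of full length $l^2$, at distance more than $l^4$ from the cuts. These pieces then lie over the same interval and are $O(l^4)$-close. This gives b).
\end{proof}

We shall also \emph{thicken} a pair $\ell$. Discard end segments of length $O(l)$ and cut the rest into pieces of length $l$. Each piece is an $l$-twin of every translate of its chord by a vector of length at most $l^2$, taken with uniform density. Averaging these translates with a smooth weight yields a measure $\psi\mu$. The Lipschitz norm of $\psi$ is bounded in terms of $l$ and a lower bound for $|W|$.

\subsection{Functionals}
Fix $q=1/100$ and $\alpha=1/8$. Let $F$ be a measurable function of standard pairs, with $|W|^qF$ bounded on each cell. We require that its integral over a family with finite $Z$, supported in finitely many cells, depend only on the measure $\nu$ that the family represents. We write $F(\nu)$ for this integral, and $\bar F_z=F(\mu_z)$. Set
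\[
o_z=\sup|W|^q|F(\ell)-\bar F_z|,\qquad t_z=\sup l^{-\alpha}|F(\ell)-F(\ell')|,\qquad \hat o_z=\sup_ye^{-\beta|y-z|}o_y .
\]
The first supremum is over the pairs in cells $z-1,z,z+1$, and the second over the twins in cell $z$. The small parameter $\beta>0$ will be chosen later. We call $F$ a \emph{functional} if all $t_z$ are finite, and \emph{harmonic} if $\cP F=F$. By Lemma~\ref{lem:twins}\,a), each bounded function of the itinerary is a functional. Since $|\bar F_{z+1}-\bar F_z|\le Co_z$, a pair within $k$ cells of $z$ satisfies
\begin{equation}\label{eq:values}
|F(\ell)-\bar F_z|\le C(1+k)e^{\beta k}\hat o_z|W|^{-q}.
\end{equation}

Suppose that $o_z+t_z\le M$ for all $z$, and that $|F-\cP F|\le\gamma\le M/2$ on the cells of an interval $I$. We then say that $F$ has \emph{defect}
\[
\gamma_z=\gamma\log(M/\gamma)+Me^{-\beta\operatorname{dist}(z,I^c)} .
\]
Note that $\gamma_y\le e^{\beta|y-z|}\gamma_z$. A functional that is controlled only on an interval is extended by constants outside it. In this way a harmonic functional with $o_z+t_z=O(e^{\beta|z|/2})$ has arbitrarily small defect on any bounded set, after restriction to a large interval.

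\begin{lem}\label{lem:regularity}
There is $\beta_0>0$ such that, uniformly for $\beta\le\beta_0$, pairs and $l$-twins in cell $z$ satisfy
\begin{gather}
|F(\ell)-\bar F_z|\le C\hat o_z|W|^{-q/2}+C\gamma_z|W|^{-q},\label{eq:short}\\
|F(\ell)-F(\ell')|\le Cl^\alpha\hat o_z+C\gamma_z.\label{eq:holder}
\end{gather}
\end{lem}
\begin{proof}
Let $d=\operatorname{dist}(z,I^c)$. Iterate $\ell$ for $k=\min\{d,\lceil C_1\log^+|W|^{-1}\rceil\}$ steps. By \eqref{eq:values} and (H-2),
\[
|F(\ell)-\bar F_z|\le k\gamma+C(1+k)e^{\beta k}\hat o_z\big(1+\theta^{qk}|W|^{-q}\big).
\]
For $\beta_0$ small this implies \eqref{eq:short}; when $k=d$ we use $\hat o_z\le M$.

For \eqref{eq:holder}, apply Lemma~\ref{lem:twins}\,b) repeatedly, at the scales $l_i=l^{2^i}$. Stage $i$ fails with probability at most $Cl_i^{1/3}$, and it ends by time $C\log(1/l_i)$. By \eqref{eq:values} and the Cauchy--Schwarz inequality, its failure contributes at most
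\[
Cl_i^{1/6-2q-C\beta}\log(1/l_i)\,\hat o_z\le Cl_i^\alpha\hat o_z
\]
to $|F(\ell)-F(\ell')|$. Stop at the first $i$ for which $Ml_i^\alpha\le\gamma$, or for which the next stage would go past time $d$. The remaining twins contribute at most $Ml_i^\alpha\le\gamma+CMe^{-cd}$. The elapsed time is $O(\log(M/\gamma))$, and each step costs at most $2\gamma$.
\end{proof}

We say that tubes converge if, on every bounded region, their scatterers eventually coincide and their forces converge in $C^2$. If the forces tend to zero, some subsequence converges, because $\Omega$ is compact.

\begin{lem}\label{lem:limit}
Let $F_k$ be functionals on a convergent sequence of tubes, with parameters $\beta_k\le\beta_0$. Suppose that $F_k(\mu_0)=0$, that $\hat o_0(F_k)$ is bounded, and that the defect at $0$ tends to zero. Then, along a subsequence, $|W|^q|F_k-F|\to0$ uniformly on each cell. The limit $F$ is a harmonic functional of the limit tube, and $o_z(F)+t_z(F)\le C\limsup_k\hat o_z(F_k)$.
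\end{lem}
\begin{proof}
In a given cell, every pair of length $l$ is a twin of one of finitely many segments. Cut pairs into pieces of length $l$ and use \eqref{eq:holder} and a diagonal argument. This gives a subsequence converging uniformly on pairs of length bounded below. Short pairs are handled by \eqref{eq:short}. The limit is a functional by dominated convergence and \eqref{eq:holder}.

It remains to see that $\cP_kF_k(\ell)\to\cP F(\ell)$. Remove from $\ell$ a set of small probability that contains a neighbourhood of the points where the limit map is singular or its image meets the boundary of a strip. On the rest, the maps $T_k$ converge in $C^1$. So the two images can be cut into $l$-twins of nearly equal weights, for any small $l$, and \eqref{eq:holder} applies. The removed set contributes little, by (H-2) and H\"older's inequality.
\end{proof}

The \emph{flux} of $F$ is defined, also when $f\ne0$, by means of the unforced map $T_0$:
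\[
j_z=F\big(\mu|_{\cM_{z+1}\cap T_0\cM_z}\big)-F\big(\mu|_{\cM_z\cap T_0\cM_{z+1}}\big).
\]
By reversibility the two measures have equal mass. So constants have no flux, and $|j_z|\le Co_z$. If $f=0$ near cell $z$, the invariance of $\mu$ gives
\begin{equation}\label{eq:conservation}
j_z-j_{z-1}=(\cP F-F)(\mu|_{\cM_z}).
\end{equation}

\subsection{A Liouville Theorem in the Absence of Forces}
Let $f=0$ and let $F$ be harmonic, so that its flux is a constant $j$. Define
\[
h(x)=F(\ell_x),\qquad \fe_z=\int_{\cM_z}(h\circ T_0-h)^2\,d\mu .
\]
By (H-4), $\ell_x(h\circ T_0)=h(x)$. Hence $\fe_z=\int_{\cM_z}(h^2\circ T_0-h^2)\,d\mu$. The sum over $a<z\le b$ is therefore the flux of $h^2$ at $b$ minus its flux at $a$. The flux of $h$ is $j$, because the sets in the definition of $j_z$ are unions of unstable manifolds. Expanding $h^2$ around $\bar F_a$ and $\bar F_b$, we find
\begin{equation}\label{eq:energy}
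\sum_{a<z\le b}\fe_z=2j(\bar F_b-\bar F_a)+O(o_a^2+o_b^2).
\end{equation}
The central step is that the energy controls the oscillation.

\begin{lem}\label{lem:poincare}
Let $F_k$ be harmonic functionals of unforced tubes, with $o_z+t_z\le M$ for all $z$ and $k$. If $\fe_z(F_k)\to0$ for every $z$, then $o_0(F_k)\to0$.
\end{lem}
\begin{proof}
Normalize $F_k(\mu_0)=0$. By Lemma~\ref{lem:limit} we may assume that the tubes converge and that $F_k\to F$. We must show that $F=0$. Constants may depend on $M$. In cell $z$ we have $|F_k(\ell)|\le C(1+|z|)|W|^{-q}$.

\emph{Step 1: $F_k$ is nearly constant on each unstable manifold.} For an interval $J\subset W^u(x)$, let $\ell_J$ be $\ell_x$ conditioned on $J$. Set
\[
\Delta_k(x)=\sup_J\ \ell_x(J)\,|F_k(\ell_J)-h_k(x)| .
\]
The interval $J$ is a union of preimages of components of $T_0^n\ell_x$, together with at most two intervals of length at most $C\theta^n$. On each full preimage, $F_k$ takes the value $h_k\circ T_0^n$. Hence
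\[
\Delta_k(x)\le\ell_x\big(|h_k\circ T_0^n-h_k|\big)+C(1+|z|)\theta^{n/2}|W^u(x)|^{-1}.
\]
Integrate using (H-4), let $k\to\infty$, and then let $n\to\infty$. We get $\int_{\cM_z}\Delta_k\,d\mu\to0$.

\emph{Step 2: compactness of $h_k$.} Partition $\cM_z$ by a grid of squares of side $l^2$. Outside a set of measure $O(l)$, the manifold $W^u(x)$ extends by $l$ on both sides of $x$. For such $x$, let $\ell^l_x$ be its piece of length $l$ centred at $x$. Then $|h_k(x)-F_k(\ell_x^l)|\le C\Delta_k(x)/l$. Unstable manifolds do not cross and have uniformly Lipschitz slopes. So the pieces associated with two points of the same square are $O(l^2)$-close, and are twins.

It follows that $h_k$ is within $C(1+|z|)l^\alpha+o(1)$, in $L^1(\cM_z)$, of a function that is constant on squares and bounded uniformly in $k$. Thus a subsequence converges in $L^1_{\rm loc}$ to some $h$. The limit satisfies $h=h\circ T_0$. Moreover, for each $l$ there is $h^l$, constant on squares, with
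\[
\|h-h^l\|_{L^1(\cM_z)}\le C(1+|z|)l^\alpha .
\]

\emph{Step 3: the Hopf argument.} Take $l_n=\theta^{n/4}$. By the invariance of $h$ and $\mu$, the norms $\|h-h^{l_n}\circ T_0^{\pm n}\|_{L^1(\cM_z)}$ are summable in $n$. So $h=\lim h^{l_n}\circ T_0^{\pm n}$ almost everywhere. By the Borel--Cantelli lemma, for almost every $x$ the points $T_0^{\pm n}x$ are eventually at distance at least $\theta^{3n/4}$ from the $n$th grid. Local stable manifolds shrink like $\theta^n$ in the future, and local unstable ones in the past. Hence $h$ is constant along both on a set of full measure. By (H-4) it is constant, and the normalization gives $h=0$.

\emph{Step 4.} Let $\psi\ge0$ be Lipschitz and supported in one cell. Write $\psi=\int_0^\infty\Id_{\{\psi>s\}}ds$ on each unstable manifold. The integral in $s$ of the number of intervals in $\{\psi>s\}$ is bounded by the variation plus the supremum of $\psi$. Therefore
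\[
\Big|F_k(\psi\mu)-\int\psi h_k\,d\mu\Big|\le C_\psi\int_{\cM_z}\Delta_k\,d\mu\to0,
\]
and $F(\psi\mu)=0$. Thickening any pair $\ell$ now gives $F(\ell)=O(l^\alpha)$ for all small $l$. So $F=0$.
\end{proof}

\begin{prop}\label{prop:liouville}
Let $f=0$ and let $F$ be harmonic, with $o_z+t_z\le M$ for all $z$.
\begin{enumerate}[a)]
\item If $j=0$, then $F$ is constant.
\item If $j=1$, then $\bar F_{z+L}-\bar F_z\ge2$ for all $z$, where $L$ depends only on $M$.
\end{enumerate}
\end{prop}
\begin{proof}
a) By \eqref{eq:energy}, $\sum_z\fe_z<\infty$. Lemma~\ref{lem:poincare}, applied to translates of $F$, gives $o_z\to0$ as $|z|\to\infty$. Then \eqref{eq:energy} shows that all $\fe_z$ vanish, and the lemma gives $o_z=0$.

b) We have $o_z\ge c$ for all $z$. By Lemma~\ref{lem:poincare} there is a length, depending only on $M$, such that the energy of every interval of that length is bounded below. Apply \eqref{eq:energy}.
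\end{proof}

\subsection{Weak Forces}

\begin{prop}\label{prop:flux}
There are $\beta,C>0$ with the following property. For each $\delta>0$ there are $\ve,C_\delta>0$ such that every functional with defect $(\gamma_z)$ satisfies
\begin{equation}\label{eq:main}
\hat o_z\le C|j_z|+C_\delta\gamma_z,\qquad |j_z-j_{z-1}|\le\tfrac\delta2|j_z|+C_\delta\gamma_z .
\end{equation}
\end{prop}
\begin{proof}
We first claim that, for suitable $\beta,\ve,C$,
\begin{equation}\label{eq:claim}
o_z\le\tfrac12\hat o_z+C(|j_z|+\gamma_z).
\end{equation}
If not, we translate and normalize to obtain a sequence with $\beta_k,\ve_k\to0$, for which $o_0=1$, $\hat o_0\le2$, $j_0\to0$ and $\gamma_0\to0$. Lemma~\ref{lem:limit} produces a harmonic functional of an unforced tube, with zero flux and $o_0=1$. Since $\beta_k\to0$, its seminorms $o_z+t_z$ are bounded uniformly in $z$. This contradicts Proposition~\ref{prop:liouville}\,a).

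Fix $\beta$ and set $\hat\jmath_z=\sup_ye^{-\beta|y-z|}|j_y|$. Taking weighted suprema in \eqref{eq:claim} gives $\hat o_z\le C(\hat\jmath_z+\gamma_z)$.

Next, for each $\eta>0$ and for $\ve$ small enough,
\[
|j_z-j_{z-1}|\le\eta\hat o_z+C_\eta\gamma_z .
\]
Otherwise Lemma~\ref{lem:limit} would produce a harmonic functional of an unforced tube with $|j_0-j_{-1}|=1$, contrary to \eqref{eq:conservation}. Summing this inequality gives $\hat\jmath_z\le|j_z|+C\beta^{-1}(\eta\hat o_z+C_\eta\gamma_z)$. For $\eta$ small the term $\hat o_z$ can be absorbed, and \eqref{eq:main} follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:coordinate}}
We take $\delta\le\beta/10$.

\emph{Existence of a harmonic functional.} Suppose first that $f$ vanishes outside a bounded region. For small $\lambda>0$ let
\[
u=\sum_{k\ge0}\lambda(1+\lambda)^{-k-1}\Id_{\{z_k>0\}},\qquad\text{so that}\qquad u-u\circ T=\lambda(\Id_{\{z_0>0\}}-u).
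\]
This functional has defect $O(\lambda\log\lambda^{-1})$. It tends uniformly to $1$ at $+\infty$ and to $0$ at $-\infty$. By \eqref{eq:conservation}, outside a bounded interval independent of $\lambda$,
\[
j_z=\lambda\sum_{y>z}\int_{\cM_y}(1-u)\,d\mu\quad(z>0),\qquad j_z=\lambda\sum_{y\le z}\int_{\cM_y}u\,d\mu\quad(z<0).
\]
So $J=\max_z|j_z|$ is attained in a bounded interval independent of $\lambda$.

Suppose that $J\le\lambda^{3/4}$. These formulas then give two cells, at distance $O(\lambda^{-1/4})$, where $\bar u\ge\frac34$ and $\bar u\le\frac14$ respectively. But \eqref{eq:main} gives $o_z=O(\lambda^{3/4})$, a contradiction for small $\lambda$. Hence $J>\lambda^{3/4}$, and Lemma~\ref{lem:limit} applies to $(u-\bar u_0)/J$ as $\lambda\to0$. It yields a harmonic functional $\Phi$ with bounded seminorms, whose flux is not identically zero.

By \eqref{eq:main}, with zero defect, the flux never vanishes. We normalize $j_0=1$ and write $j_z=e^{V_z}$. Then \eqref{eq:main} and \eqref{eq:holder} give
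\begin{equation}\label{eq:Phi}
|V_{z+1}-V_z|\le\delta,\qquad o_z(\Phi)+t_z(\Phi)\le Ce^{V_z},
\end{equation}
with $C$ independent of $\delta$. For a general force, cut it off smoothly far away and apply Lemma~\ref{lem:limit} once more. The bounds \eqref{eq:Phi} persist.

\emph{Locality.} Let $\Phi,\Phi'$ be such functionals for two tubes that agree on the cells $|z|\le n$. On that interval, apart from its ends, $\Phi-\Phi'$ is harmonic and has $j_0=0$, with $M=Ce^{\delta n}$. By \eqref{eq:main}, $|j_1(\Phi)-j_1(\Phi')|\le Ce^{-\beta n/2}$. In particular $V_1$ does not depend on the choice of $\Phi$. Since a translate of $e^{-V_z}\Phi$ is an admissible choice for the translated tube, Theorem~\ref{thm:potential}\,a) follows.

\emph{Property a).} There is a fixed $L$ such that, for $\ve$ small,
\[
\bar\Phi_{z+L}-\bar\Phi_z\ge e^{V_z}\qquad\text{for all }z.
\]
Otherwise we let $\ve,\delta\to0$ and apply Lemma~\ref{lem:limit} to translates of $e^{-V_z}(\Phi-\bar\Phi_z)$, which contradicts Proposition~\ref{prop:liouville}\,b). Let $\phi$ be the linear interpolation of $\bar\Phi$ on $L\bZ$. Then $\phi'\asymp e^{V_z}$.

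By \eqref{eq:Phi}, a long pair in cell $z$ has $\phi(z-C)\le\Phi(\ell)\le\phi(z+C)$. For any pair, optional stopping gives $\Phi(\ell)=E_\ell\Phi(\ell_\varsigma)$; this is justified by \eqref{eq:return} and (H-2), as $\delta$ is small. By \eqref{eq:return}, $\varsigma$ exceeds $k=\lceil C\log^+|W|^{-1}\rceil$ only by an amount with a uniform exponential tail. Therefore
\[
\Phi(\ell)\le E_\ell\phi(z+\varsigma+C)\le\phi(z+k+C)+Ce^{V_{z+k}}\le\phi(z+k+C'),
\]
and similarly from below. So $\zeta=\phi^{-1}\circ\Phi$ has the required properties.

\emph{Property b).} Fix $A$, and let first $f=0$. The forward and backward ergodic averages of the indicator of $\bigcup_{|z|\le A}\cM_z$ converge to the same invariant $L^2$ function. The forward limit is constant along stable manifolds, and the backward one along unstable manifolds. By (H-4) the limit is constant, and so it is zero.

Given $\eta>0$, each unforced tube thus has a time $k$ with $P_{\mu_0}(|z_k|\le A)<\eta$. This inequality involves finitely many letters and persists under small forces. By compactness of $\Omega$, we can take $k\le K$ for all tubes, with $K$ fixed. By thickening and Lemma~\ref{lem:twins}\,a), a long pair in cell $0$ satisfies
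\[
P_\ell(|z_k|\le A)\le C_l\eta+Cl^{1/3}\le\tfrac12,
\]
if we choose first $l$ and then $\eta$.

By (H-2), with probability at least $\frac14$ we have both $|z_k|>A$ and $m(\ell_k)\le C$. For $\delta\le A^{-1}$ this gives $E_\ell|X_k-\phi(0)|\ge c(A-C)$, whereas $|X_0-\phi(0)|\le C$. Choose $A$ large, use that $|X_n-\phi(0)|$ is a submartingale, and translate.

\emph{Property c).} For $z<b$ let $d=b-z$ and $a_z=e^{-V_z}j_z(u)$. The functional $u-a_z\Phi$ has zero flux at $z$. It is harmonic within distance $d$ of $z$, with $M=Ce^{\delta d}$ there. By \eqref{eq:main},
\[
o_z(u-a_z\Phi)+e^{V_z}|a_z-a_{z-1}|\le Ce^{-\beta d/2}.
\]
So $a_z$ tends to a limit $a$ as $z\to-\infty$, and $o_z(u-a\Phi)\le Ce^{-\beta d/2}$. In particular $\bar u_z-a\bar\Phi_z$ converges as $z\to-\infty$. Since $u$ is bounded, and $\bar\Phi_z\to-\infty$ when $\Sigma_-=\infty$, we must have $a=0$. The claim follows with $u^*=\lim_{z\to-\infty}\bar u_z$. \qed

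\section{Application: The Gaussian Thermostat}\label{sec:thermostat}

Equation \eqref{eq:thermostat} corresponds to $f=-\nabla U\cdot(-\sin\vartheta,\cos\vartheta)$. The flow is reversible and its divergence is $\nabla U\cdot\mathbf v$. Hence $T$ preserves $\mu^U=e^{-U}\mu$, a classical consequence of the structure found in \cite{DM96}. This identifies the effective potential.

\begin{prop}\label{prop:explicit}
If $\|\nabla U\|_{C^2}$ is small enough, then $|V_z-U(z,0)+U(0,0)|\le C$ for all $z$.
\end{prop}
\begin{proof}
Define the flux $j^U_z$ as $j_z$, with $T$ and $\mu^U$ in place of $T_0$ and $\mu$. It vanishes on constants, by reversibility. It satisfies the analogue of \eqref{eq:conservation}, by invariance. So $j^U_z(\Phi)$ is a constant $j^U$.

The functional $F=e^{-V_z}(\Phi-\bar\Phi_z)$ has $j_z(F)=1$ and, by \eqref{eq:Phi}, uniformly bounded seminorms near $z$. As $\ve\to0$, the density $e^{U(z,0)-U}$ tends to $1$ near cell $z$. By Lemma~\ref{lem:limit} and the last paragraph of its proof, it follows that
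\[
e^{U(z,0)}j^U_z(F)-j_z(F)\to0,
\]
uniformly in $z$ and in the tube. For small $\ve$, then, $e^{U(z,0)-V_z}j^U\in[\frac12,2]$ for all $z$. Comparing with $z=0$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:preview}]
By Proposition~\ref{prop:explicit}, $V$ stays within bounded distance of the random walk with steps $u_z$. Hence $\bE v=\bE u_0$, $\sigma^2=\Var u_0$ and $\Lambda(p)=\log\bE e^{pu_0}$. The statement is now a special case of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
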